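\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,bm}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\dd}{{\textup d}}
\newcommand{\id}{{\rm id}}
\newcommand{\go}{\rightsquigarrow}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Controllability of the 3D compressible Euler and Navier--Stokes systems by one scalar control}
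\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\textbf{Abstract.} We construct an explicit smooth vector field $\bm\phi$ on the 3D torus such that forces of the form $a(t)\bm\phi(\bm x)$ control both the velocity and the density of a barotropic gas. Controllability is global, holds in any positive time, and is approximate in Sobolev norms and exact in finite-dimensional projections. This lowers the dimension of the control space for the compressible Euler system from $45$ to the optimal value $1$. The same field controls the compressible Navier--Stokes system.}

\tableofcontents

\section{Introduction}

The velocity $\bm u$ and the density $\rho>0$ of a barotropic fluid filling the torus $\T^3=\R^3/2\pi\Z^3$ obey the equations
\begin{align}
\rho(\p_t\bm u+(\bm u\cdot\nabla)\bm u)-L\bm u+\nabla p(\rho)&=\rho\bm f,\label{I1}\\
\p_t\rho+\nabla\cdot(\rho\bm u)&=0,\label{I2}\\
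\bm u(0)=\bm u_0,\quad\rho(0)&=\rho_0.\label{I3}
\end{align}
The pressure law $p\in C^\infty(0,\infty)$ satisfies $p'>0$, and $L\bm u=\mu\Delta\bm u+\nu\nabla(\nabla\cdot\bm u)$. We treat together the Euler system, for which $\mu=\nu=0$, and the Navier--Stokes system, for which $\mu>0$ and $\nu\ge0$. For large data the theory of regular solutions is local in time, so a control must also keep the solution regular until the final time.

Write $\bm f=\tilde{\bm f}+\bm\eta$, where $\tilde{\bm f}$ is given and the control $\bm\eta$ takes values in a fixed space $\bm E$ of vector fields. Nersisyan \cite{N11} found a space $\bm E$ of dimension $45$ for which the Euler system is approximately controllable and exactly controllable in projections. We prove that dimension one is enough, with or without viscosity. Below, $H^k$ and $\bm H^k$ are the scalar and vector Sobolev spaces on $\T^3$, with norm $\|\cdot\|_k$, and $J_T=[0,T]$.

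\begin{maintheorem}
There is a vector field $\bm\phi\in C^\infty(\T^3,\R^3)$, independent of $p,\mu,\nu$, with the following property. Let $k\ge3$ be an integer, let $T,\e>0$ and $\tilde{\bm f}\in C(J_T,\bm H^k)$. Let $\bm u_0,\hat{\bm u}\in\bm H^k$, and let $\rho_0,\hat\rho\in H^k$ be positive functions such that
\begin{equation}\label{mass}
\int_{\T^3}\rho_0\,\dd\bm x=\int_{\T^3}\hat\rho\,\dd\bm x.
\end{equation}
Then there is a scalar function $a\in C_c^\infty(0,T)$ such that problem \eqref{I1}--\eqref{I3} with $\bm f=\tilde{\bm f}+a(t)\bm\phi(\bm x)$ has a unique regular solution on $J_T$, and
\[
\|(\bm u(T),\rho(T))-(\hat{\bm u},\hat\rho)\|_{\bm H^k\times H^k}<\e.
\]
If the target is a regular point of a continuous $\R^N$-valued function $\bm F$ of the state, then $a$ can be chosen so that, in addition,
\[
\bm F(\bm u(T),\rho(T))=\bm F(\hat{\bm u},\hat\rho).
\]
\end{maintheorem}

Regular points are understood as in \cite{N11}. Their definition and the formula for $\bm\phi$ are given in Subsection \ref{S31}. Condition \eqref{mass} is forced by conservation of mass, and the number of controls obviously cannot be reduced further. The theorem also relaxes the assumptions $k\ge4$ and $\tilde{\bm f}\in C^\infty(J_T,\bm H^{k+2})$ made in \cite{N11}.

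The field $\bm\phi$ is not a trigonometric polynomial. If only finitely many Fourier modes may be forced, we obtain the same conclusions with two controls, namely with
\begin{equation}\label{E2}
\bm E={\rm span}\{(1,3,9),\ (\sin x_2,\sin x_3,\sin x_1)\}.
\end{equation}
This plane lies in the $45$-dimensional space of \cite{N11}. We do not know whether a single trigonometric polynomial can suffice.

We now place the result among earlier ones. For compressible fluids, most of the literature concerns boundary controls: see Li and Rao \cite{LR} for 1D hyperbolic systems, Glass \cite{G} for the 1D isentropic Euler system, and Ervedoza, Glass and Guerrero \cite{EGG} for local controllability of viscous flows. Control by a finite-dimensional force goes back to Agrachev and Sarychev \cite{AS05,AS06}, who studied the 2D incompressible equations. Their method was carried over to the 3D incompressible Navier--Stokes system by Shirikyan \cite{S06,S07} and to the 3D Euler systems by Nersisyan \cite{N10,N11}. For the 3D incompressible Navier--Stokes system, Nersesyan \cite{V15} gave a control space of dimension six, and later a proof of controllability by linearisation \cite{V21}. Glatt-Holtz, Herzog and Mattingly \cite{GHM} developed an approach based on large impulses and scaling limits. Recently, Agrachev and Kazandjian \cite{AK} generated volume-preserving diffeomorphisms of a torus from one vector field and all translations. To our knowledge, \cite{N11} has remained the best result for the 3D compressible Euler system, and no analogue was known for the 3D compressible Navier--Stokes system.

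The Agrachev--Sarychev method enlarges $\bm E$ by directions $-(\bm\zeta\cdot\nabla)\bm\zeta$ with $\bm\zeta\in\bm E$, and it needs each new direction with both signs. When $\bm E$ is a line, only one sign occurs, so the procedure does not start. We replace it by the following argument.
\begin{enumerate}
\item[(i)] After a large impulse, the fluid follows for a short time a solution $\bm Z$ of the inviscid Burgers equation. If $\bm Z$ begins and ends in directions that we control, a second large impulse stops the motion. A bounded impulse given on the way is transported by $\bm Z$ and yields a new direction, with either sign.
\item[(ii)] We take $\bm\phi=\bm\omega+\bm m$, where $\bm\omega\in\Z^3$ and $\bm m$ is a sum of straight jets with disjoint supports. The Burgers solution issued from $\bm\phi$ is a travelling wave that returns exactly to $\bm\phi$. Rule (i) then gives $\bm\omega$, next six shear modes, and finally all of $\bm H^k$.
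\item[(iii)] Once the velocity can be changed at will, finitely many fast motions bring the density close to any target of the same mass.
\end{enumerate}
Step (i) is a form of Coron's return method \cite{C}, and we organise the successive limits in the spirit of \cite{GHM}. Fields such as $\bm m$ are the Mikado flows that Daneri and Sz\'ekelyhidi \cite{DS} introduced for convex integration. Translations are also used to separate Fourier modes in \cite{AK}. Step (iii) relies on Moser's interpolation of densities \cite{M}, which appears in \cite{N11} as well, and exactness in projections comes from Brouwer's theorem, as in \cite{S07,N11}. The main new point is (ii).

\medskip
\textbf{Notation.} Vector quantities are printed in bold, $\bm e_1,\bm e_2,\bm e_3$ is the standard basis, and coordinate indices are taken modulo $3$. The Jacobian matrix of $\bm z$ is $D\bm z$, so that $(D\bm z)\bm w=(\bm w\cdot\nabla)\bm z$. We put $\HH^k=\bm H^k\times H^k$ and keep the symbol $\|\cdot\|_k$ for its norm. A field $\bm w\in\bm H^k$ is identified with $(\bm w,0)\in\HH^k$. The projection onto the Fourier modes $|\bm l|\le n$ is $\Pi_n$. Spaces of continuous maps on a compact set carry the topology of uniform convergence. Throughout, $k\ge3$ is an integer, and $C$ denotes various positive constants.

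\section{Preliminaries on the 3D compressible systems}

\subsection{Local well-posedness}

Put $g=\log\rho$, $h(g)=p'(e^g)$ and $\bm V=(\bm u,g)$. Equations \eqref{I1}, \eqref{I2} become
\begin{equation}\label{sys}
\p_t\bm V+\bm N(\bm V)=\bm f,
\end{equation}
where
\[
\bm N(\bm V)=\sum_{j=1}^3A_j(\bm V)\p_j\bm V-e^{-g}L\bm u,\qquad
A_j(\bm V)=u_jI+\begin{pmatrix}0&h(g)\bm e_j\\ \bm e_j^{\top}&0\end{pmatrix}.
\]
The matrix $A_0(\bm V)={\rm diag}(1,1,1,h(g))$ is positive definite, and every $A_0A_j$ is symmetric. By an $\HH^k$-solution, or regular solution, we mean a solution that is continuous in time with values in $\HH^k$ and, if $\mu>0$, has $\bm u$ locally square integrable in time with values in $\bm H^{k+1}$. Such a solution conserves the mass $\int_{\T^3}e^g\dd\bm x$.

We take the following classical result as known. See \cite{K} and \cite[Chapter 16]{T} for $\mu=0$, and \cite{VH,MN,Se} for $\mu>0$; the proofs written for the whole space apply equally to the torus.

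\begin{theorem}\label{Tloc}
Let $\bm V_0\in\HH^k$ and $\bm f\in C([t_0,t_1],\bm H^k)$. Then \eqref{sys} has a unique maximal $\HH^k$-solution with $\bm V(t_0)=\bm V_0$. If its $\HH^k$-norm is bounded on its interval of existence, then this interval is $[t_0,t_1]$.
\end{theorem}

We shall freely use the standard inequalities
\begin{align}
\|ab\|_r&\le C\|a\|_{k-1}\|b\|_r,&&0\le r\le k-1,\label{prod1}\\
\|ab\|_k&\le C(\|a\|_k\|b\|_{k-1}+\|a\|_{k-1}\|b\|_k),\label{prod2}\\
\|\p^\alpha(ab)-a\p^\alpha b\|_0&\le C\|a\|_k\|b\|_{r-1},&&1\le|\alpha|\le r\le k.\label{comm}
\end{align}
Moreover, if $A$ is a smooth function and $\bm V,\bm V'$ lie in a fixed ball of $\HH^k$, then
\begin{equation}\label{comp}
\|A(\bm V)\|_{k+1}\le C(1+\|\bm V\|_{k+1}),\qquad\|A(\bm V)-A(\bm V')\|_r\le C\|\bm V-\bm V'\|_r
\end{equation}
for $r=k-1,k$; see \cite[Chapter 13]{T}.

\subsection{Continuity of the resolving operator along fast motions}

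Let $J=[s_0,s_1]$. Denote by $\BB(J)$ the set of solutions $\bm Z\in C^\infty(J\times\T^3,\R^3)$ of the Burgers equation
\begin{equation}\label{burg}
\p_s\bm Z+(\bm Z\cdot\nabla)\bm Z=0,
\end{equation}
with the metric of $C(J,\bm H^{k+2})$. For $\bm Z\in\BB(J)$ and $\de>0$, write a solution of \eqref{sys} at the time $t=t_0+\de(s-s_0)$ as
\begin{equation}\label{ansatz}
\de^{-1}\bm Z(s)+\bm V(s).
\end{equation}
The terms of order $\de^{-2}$ cancel by \eqref{burg}, and \eqref{sys} is equivalent to
\begin{equation}\label{resc}
\p_s\bm V+(\bm Z\cdot\nabla)\bm V+\de\bm N(\bm V)=\bm Q(\bm Z,\bm V)+\bm q,\qquad\bm V(s_0)=\bm V_0,
\end{equation}
where $\bm q(s)=\de\bm f(t)$ and
\[
\bm Q(\bm Z,\bm V)=\big(e^{-g}L\bm Z-(\bm u\cdot\nabla)\bm Z,\ -\nabla\cdot\bm Z\big).
\]
Problem \eqref{resc} also makes sense for $\de=0$. In that case one solves a linear transport equation for $g$ and then another for $\bm u$, and obtains a unique solution in $C(J,\HH^k)$. For $\de>0$, solutions are understood as in Theorem \ref{Tloc}. The data $\bm U=(\de,\bm Z,\bm V_0,\bm q)$ range over the metric space
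\[
\DD=[0,\infty)\times\BB(J)\times\HH^k\times C(J,\bm H^k).
\]

\begin{theorem}\label{Tpert}
The set of $\bm U\in\DD$ for which \eqref{resc} has a solution on the whole of $J$ is open and contains all data with $\de=0$. On this set, the resolving operator $\bm U\mapsto\bm V\in C(J,\HH^k)$ is continuous.
\end{theorem}

By compactness, the theorem extends to families. If a continuous family of data, indexed by a compact space, lies in this open set, then so does every uniformly close family, and uniform convergence of the data implies uniform convergence of the solutions.

\begin{proof}
We use the regularisation argument of Bona and Smith \cite{BS}.

\medskip\noindent\textbf{Step 1. A linear estimate.} Let $\bm V$ solve \eqref{resc} on an interval starting at $s_0$, on which $\de$, $\|\bm Z\|_{k+2}$ and $\|\bm V\|_k$ do not exceed $R$. For $\bm Y=(\bm y,\gamma)$ put
\[
\PP\bm Y=\p_s\bm Y+(\bm Z\cdot\nabla)\bm Y+\de\sum_jA_j(\bm V)\p_j\bm Y-\de e^{-g}L\bm y.
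\]
Let $r\in\{k-1,k\}$. Suppose that $\bm Y$ is continuous in $\HH^r$, with $\bm y$ square integrable in $\bm H^{r+1}$ if $\de\mu>0$. Suppose also that $\PP\bm Y=\bm\Phi+\de\bm\Psi$, where $\bm\Psi$ has only velocity components and $\bm\Psi=0$ if $\mu=0$. We claim that
\begin{equation}\label{lin}
\|\bm Y(s)\|_r^2\le C(R)\Big(\|\bm Y(s_0)\|_r^2+\int_{s_0}^s\big(\|\bm\Phi\|_r^2+\|\bm\Psi\|_{r-1}^2\big)\dd s'\Big).
\end{equation}

Consider the energy $\mathcal E=\sum_{|\alpha|\le r}\int A_0(\bm V)\p^\alpha\bm Y\cdot\p^\alpha\bm Y\,\dd\bm x$, which is equivalent to $\|\bm Y\|_r^2$. The computation of its derivative is justified in the usual way by Friedrichs mollifiers. The equation for $g$ shows that $\p_sA_0(\bm V)$ is bounded in $L^\infty$. By symmetry, integration by parts and \eqref{comm}, the first-order terms contribute at most $C\|\bm Y\|_r^2$. For the viscous term, integration by parts gives
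\[
-\int e^{-g}L\bm v\cdot\bm v\,\dd\bm x\ge c\mu\|\nabla\bm v\|_0^2-C\mu\|\nabla\bm v\|_0\|\bm v\|_0,\qquad\bm v=\p^\alpha\bm y,
\]
with $c>0$, and \eqref{comm} bounds the $L^2$-norm of the commutator $[\p^\alpha,e^{-g}]L\bm y$ by $C\mu\|\bm y\|_{r+1}$. In the term containing $\bm\Psi$ we move one derivative onto $\bm y$. Altogether,
\[
\frac{\dd\mathcal E}{\dd s}+c\de\mu\|\bm y\|_{r+1}^2\le C\|\bm Y\|_r^2+C\|\bm\Phi\|_r^2+C\de\mu\big(\|\bm Y\|_r+\|\bm\Psi\|_{r-1}\big)\|\bm y\|_{r+1},
\]
where the terms with the factor $\de\mu$ are absent if $\de\mu=0$. The inequalities of Young and Gronwall give \eqref{lin}, uniformly in $\de\in[0,R]$.

\medskip\noindent\textbf{Step 2. Higher regularity.} Assume in addition that $\bm V_0\in\HH^{k+1}$ and $\bm q\in C(J,\bm H^{k+1})$. As long as $\bm V$ is an $\HH^{k+1}$-solution, we have $\PP\p_i\bm V=\bm\Phi+\de\bm\Psi$ with
\begin{align*}
\bm\Phi&=\p_i\big(\bm Q(\bm Z,\bm V)+\bm q\big)-(\p_i\bm Z\cdot\nabla)\bm V-\de\sum_j\p_i\big(A_j(\bm V)\big)\p_j\bm V,\\
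\bm\Psi&=\p_i(e^{-g})L\bm u.
\end{align*}
By \eqref{prod1}, \eqref{prod2} and \eqref{comp},
\[
\|\bm\Phi\|_k+\|\bm\Psi\|_{k-1}\le C(1+\|\bm V\|_{k+1}+\|\bm q\|_{k+1}).
\]
Thus \eqref{lin} and Gronwall's inequality yield
\begin{equation}\label{high}
\|\bm V(s)\|_{k+1}\le C(R,\bm Z)\big(1+\|\bm V_0\|_{k+1}+\|\bm q\|_{C(J,\bm H^{k+1})}\big).
\end{equation}
By Theorem \ref{Tloc}, $\bm V$ is therefore an $\HH^{k+1}$-solution, and \eqref{high} holds, for as long as $\|\bm V\|_k\le R$.

\medskip\noindent\textbf{Step 3. Comparison with smooth solutions.} Fix $\bm U=(\de,\bm Z,\bm V_0,\bm q)$ whose solution $\bm V$ exists on $J$, and set
\[
R=2+\de+\|\bm Z\|_{C(J,\bm H^{k+2})}+\|\bm V\|_{C(J,\HH^k)}.
\]
For $n\ge1$, let $\bm V_n=(\bm u_n,g_n)$ be the solution with data $(\de,\bm Z,\Pi_n\bm V_0,\Pi_n\bm q)$, and put
\[
\e_n=\|\bm V_0-\Pi_n\bm V_0\|_k+\|\bm q-\Pi_n\bm q\|_{C(J,\bm H^k)}.
\]
Then $\e_n\to0$, and the same expression with $k-1$ in place of $k$ is at most $C\e_n/n$. Let $\bm V'=(\bm u',g')$ be the solution with data $\bm U'=(\de',\bm Z',\bm V_0',\bm q')$ at distance $d\le1$ from $\bm U$.

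We work on an interval starting at $s_0$ on which $\bm V'$ and $\bm V_n$ exist and are bounded by $R$ in $\HH^k$. Constants $C$ depend only on $\bm U$, while constants $C_n$ may also depend on $n$. Step 2, used for $k$ and then for $k+1$, gives
\[
\|\bm V_n\|_{k+1}\le Cn,\qquad\|\bm V_n\|_{k+2}\le C_n.
\]
Let $\PP'$ be the operator associated with $\de',\bm Z',\bm V'$. The difference $\bm Y=\bm V'-\bm V_n$ satisfies $\PP'\bm Y=\bm\Phi+\de'\bm\Psi$, where
\begin{align*}
\bm\Phi={}&\bm q-\Pi_n\bm q+\bm Q(\bm Z,\bm V')-\bm Q(\bm Z,\bm V_n)-\de'\sum_j\big(A_j(\bm V')-A_j(\bm V_n)\big)\p_j\bm V_n\\
&+\bm q'-\bm q+\bm Q(\bm Z'-\bm Z,\bm V')-((\bm Z'-\bm Z)\cdot\nabla)\bm V_n-(\de'-\de)\bm N(\bm V_n),\\
\bm\Psi={}&(e^{-g'}-e^{-g_n})L\bm u_n.
\end{align*}
The second line of $\bm\Phi$ has $\HH^k$-norm at most $C_nd$. Applying \eqref{prod1}, \eqref{prod2} and \eqref{comp} to the other terms, we get, for $r=k-1,k$,
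\[
\|\bm\Phi\|_r+\|\bm\Psi\|_{r-1}\le C\big(\|\bm Y\|_r+n^{r-k+1}\|\bm Y\|_{k-1}+n^{r-k}\e_n\big)+C_nd.
\]
Estimate \eqref{lin} with $r=k-1$ and Gronwall's inequality give $\|\bm Y\|_{k-1}\le C\e_n/n+C_nd$. Inserting this into \eqref{lin} with $r=k$, we arrive at
\begin{equation}\label{BS}
\|\bm V'(s)-\bm V_n(s)\|_k\le C\e_n+C_nd.
\end{equation}

Take first $\bm U'=\bm U$ and $n$ so large that $C\e_n\le1/4$. Then \eqref{BS} improves the bound $\|\bm V_n\|_k\le R$ to $\|\bm V_n\|_k\le R-1$. Hence $\bm V_n$ exists on $J$ and stays within $C\e_n$ of $\bm V$. Now let $\bm U'$ satisfy $C_nd\le1/4$. The same continuation argument shows that $\bm V'$ exists on $J$ and that
\[
\|\bm V'-\bm V\|_{C(J,\HH^k)}\le2C\e_n+C_nd.
\]
Choosing $n$ large and then $d$ small proves the theorem.
\end{proof}

\subsection{The limit system}

Let $\bm Z\in\BB([0,\sigma])$ and $\bm z=\bm Z(0)$. Since $\bm Z$ is constant along its own trajectories, its flow is $\id+s\bm z$, and
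\begin{equation}\label{char}
\bm Z(s,\bm x+s\bm z(\bm x))=\bm z(\bm x).
\end{equation}
Conversely, if $\bm z$ is smooth and $\id+s\bm z$ is a diffeomorphism of $\T^3$ for each $s\in[0,\sigma]$, then \eqref{char} defines an element of $\BB([0,\sigma])$.

For $s,s'\in[0,\sigma]$, in either order, let $\Lambda^{\bm Z}_{s',s}:\HH^k\to\HH^k$ be the map taking $\bm V(s)$ to $\bm V(s')$ for solutions of the equation in \eqref{resc} with $\de=0$ and $\bm q=0$. We also define
\begin{equation}\label{Mdef}
(\MM^{\bm z}_s\bm w)(\bm x)=(I+sD\bm z(\bm x))\,\bm w(\bm x+s\bm z(\bm x)).
\end{equation}
Finally, for an orientation-preserving diffeomorphism $\chi$ we put
\[
\chi_\sharp g=(g-\log\det D\chi)\circ\chi^{-1}.
\]
Thus $e^{\chi_\sharp g}$ is the push-forward of the density $e^g$ by $\chi$.

\begin{lemma}\label{Llim}
Let $\bm V=(\bm u,g)\in\HH^k$, $\bm w\in\bm H^k$ and $s\in[0,\sigma]$.
\begin{enumerate}
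\item[(i)] The last component of $\Lambda^{\bm Z}_{s,0}\bm V$ is $(\id+s\bm z)_\sharp g$.
\item[(ii)] We have $\Lambda^{\bm Z}_{0,s}(\Lambda^{\bm Z}_{s,0}\bm V+\bm w)=\bm V+\MM_s^{\bm z}\bm w$.
\item[(iii)] The field $\check{\bm Z}(s)=-\bm Z(\sigma-s)$ belongs to $\BB([0,\sigma])$, and $\Lambda^{\check{\bm Z}}_{\sigma,0}=\Lambda^{\bm Z}_{0,\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $e^g$ solves the continuity equation with velocity $\bm Z$, which gives (i).

Two solutions whose last components agree at one time have the same last component at all times. The difference $\bm y$ of their velocities then solves
\[
\p_s\bm y+(\bm Z\cdot\nabla)\bm y+(D\bm Z)\bm y=0.
\]
Differentiating \eqref{char}, we find $D\bm Z(s,\bm x+s\bm z)=D\bm z\,(I+sD\bm z)^{-1}$. The two factors commute, so
\[
\frac{\dd}{\dd s}\Big[(I+sD\bm z)\,\bm y(s,\bm x+s\bm z)\Big]=(D\bm z)\bm y-(I+sD\bm z)(D\bm Z)\bm y=0.
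\]
Hence $\bm y(0)=\MM^{\bm z}_s\bm y(s)$, which is (ii).

Direct substitution shows that $\check{\bm Z}$ solves \eqref{burg}. When $\de=0$ and $\bm q=0$, all terms of \eqref{resc} other than $\p_s\bm V$ are linear in $\bm Z$, including the viscous one. So if $\bm V(s)$ is a solution for $\bm Z$, then $\bm V(\sigma-s)$ is a solution for $\check{\bm Z}$. This proves (iii).
\end{proof}

\section{Main results}

\subsection{Controllability with one and two controls}\label{S31}

Fix $T>0$, a force $\tilde{\bm f}\in C(J_T,\bm H^k)$ and a finite-dimensional subspace $\bm E\subset\bm H^k$. We study the system
\begin{equation}\label{csys}
\p_t\bm V+\bm N(\bm V)=\tilde{\bm f}+\bm\eta,\qquad\bm\eta(t)\in\bm E.
\end{equation}
For $\alpha>0$, let $\HH^k_\alpha$ be the set of $(\bm u,g)\in\HH^k$ with $\int e^g\dd\bm x=\alpha$. The next two definitions follow \cite{N11}.

\begin{definition}
Let $\bm F:\HH^k_\alpha\to\R^N$ be continuous. We call $\hat{\bm V}\in\HH^k_\alpha$ a regular point of $\bm F$ if, on some closed ball $B$ of positive radius centred at $\bm F(\hat{\bm V})$, the map $\bm F$ has a continuous right inverse $\bm G:B\to\HH^k_\alpha$ that sends the centre to $\hat{\bm V}$.
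\end{definition}

For instance, every point is regular if $\bm F$ lists finitely many independent real Fourier coefficients of $\bm u$ and of $\rho=e^g$, the mean of $\rho$ excepted.

\begin{definition}
System \eqref{csys} is controllable at time $T$ if the following holds for all $\e,\alpha>0$ and $\bm V_0,\hat{\bm V}\in\HH^k_\alpha$. There is $\bm\eta\in C_c^\infty((0,T),\bm E)$ such that the $\HH^k$-solution issued from $\bm V_0$ exists on $J_T$ and $\|\bm V(T)-\hat{\bm V}\|_k<\e$. Furthermore, if $\hat{\bm V}$ is a regular point of a continuous map $\bm F:\HH^k_\alpha\to\R^N$, then $\bm\eta$ can be chosen so that also $\bm F(\bm V(T))=\bm F(\hat{\bm V})$.
\end{definition}

Our sufficient condition for controllability is expressed through the operators \eqref{Mdef}.

\begin{definition}
A closed subspace $\bm W\subset\bm H^k$ is stable if, for every $\sigma>0$ and every $\bm Z\in\BB([0,\sigma])$ with $\bm Z(0),\bm Z(\sigma)\in\bm W$, we have
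\[
\MM_s^{\bm Z(0)}\bm W\subset\bm W\quad\text{for all }s\in[0,\sigma].
\]
The space $\bm E$ is generating if the only stable subspace containing it is $\bm H^k$.
\end{definition}

Note that $\bm Z(s)$ need not belong to $\bm W$ at intermediate times.

\begin{theorem}\label{Tmain}
If $\bm E$ is generating, then system \eqref{csys} is controllable at time $T$.
\end{theorem}

The proof begins in Subsection \ref{S32}. We first construct a generating line.

Take the $2\pi$-periodic function equal to $3$ on $[\pi/6,5\pi/6]$ and to $0$ on the rest of $[0,2\pi)$. Let $\theta$ be its convolution with a smooth kernel of integral one supported in $(-\pi/6,\pi/6)$. The support and the Fourier coefficients $\theta_n$ of $\theta$ satisfy
\begin{equation}\label{theta}
{\rm supp}\,\theta\subset(0,\pi)+2\pi\Z,\qquad\theta_0=1,\qquad\theta_{3n}=0\ \text{ for }n\ne0.
\end{equation}
Define
\begin{equation}\label{phi}
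\begin{gathered}
\bm\phi=\bm\omega+\bm m,\qquad\bm\omega=(1,3,9),\\
m_j(\bm x)=\theta(20x_{j+1})\,\theta(20x_{j+2}+\pi)\sin x_{j+1},\qquad j=1,2,3.
\end{gathered}
\end{equation}

\begin{lemma}\label{Lgen}
The line $\R\bm\phi$ and the plane \eqref{E2} are generating for every $k\ge3$.
\end{lemma}

The map $g\mapsto e^g$ is a homeomorphism of $H^k$ onto the set of positive functions in $H^k$. Therefore Theorem \ref{Tmain} and Lemma \ref{Lgen} imply the Main theorem, as well as its version for the plane \eqref{E2}.

\begin{proof}[Proof of Lemma \ref{Lgen}]
Let $\bm W$ be a stable subspace containing $\bm\phi$.

\medskip\noindent\textbf{Step 1.} We show that $\bm\omega\in\bm W$. The function $m_j$ does not depend on $x_j$. It contains the factor $\theta(20x_{j+2}+\pi)$, whereas $m_{j+1}$ contains $\theta(20x_{j+2})$. By \eqref{theta}, the supports of $m_1,m_2,m_3$ are thus pairwise disjoint. It follows that $(\bm m\cdot\nabla)\bm m=0$. In other words, $\bm m$ is a stationary solution of \eqref{burg}. Using \eqref{char} and the fact that every $\omega_j$ is odd, we obtain
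\begin{equation}\label{mik}
(D\bm m)\bm m=0,\qquad\bm m(\bm x+s\bm m(\bm x))=\bm m(\bm x),\qquad\bm m(\bm x+\pi\bm\omega)=-\bm m(\bm x).
\end{equation}
The travelling wave $\bm Z(s,\bm x)=\bm\omega+\bm m(\bm x-s\bm\omega)$ solves \eqref{burg}, and $\bm Z(0)=\bm Z(2\pi)=\bm\phi$. Hence $\MM^{\bm\phi}_s\bm\phi\in\bm W$ for $0\le s\le2\pi$. For $n=0,1,2$, relations \eqref{mik} give
\[
\MM^{\bm\phi}_{n\pi}\bm\phi=(I+n\pi D\bm m)\big(\bm\omega+(-1)^n\bm m\big)=\bm\omega+(-1)^n\bm m+n\pi(\bm\omega\cdot\nabla)\bm m.
\]
Consequently,
\[
4\bm\omega=3\bm\phi+2\MM^{\bm\phi}_\pi\bm\phi-\MM^{\bm\phi}_{2\pi}\bm\phi\in\bm W.
\]

\medskip\noindent\textbf{Step 2.} We show that $\bm W$ contains the six shear modes
\begin{equation}\label{shear}
\bm e_j\sin x_{j+1},\quad\bm e_j\cos x_{j+1},\qquad j=1,2,3.
\end{equation}
Stability applied to $\bm Z\equiv\bm\omega$ gives $\bm\phi(\cdot+s\bm\omega)\in\bm W$ for all $s\ge0$. We have
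\begin{multline*}
m_j(\bm x+s\bm\omega)=\sin(x_{j+1}+s\omega_{j+1})\\
\times\sum_{n,n'\in\Z}(-1)^{n'}\theta_n\theta_{n'}\,e^{20i(nx_{j+1}+n'x_{j+2})}\,e^{20is(n\omega_{j+1}+n'\omega_{j+2})}.
\end{multline*}
Let $(n,n')\ne(0,0)$. If $n\omega_{j+1}+n'\omega_{j+2}=0$, then $n$ or $n'$ is a nonzero multiple of $3$, and the term vanishes by \eqref{theta}. Otherwise the term, multiplied by the sine, has frequencies in $s$ of modulus at least $20-9=11$. Thus, up to harmonics in $s$ of order at least $11$, the function $\bm\phi(\bm x+s\bm\omega)$ equals
\begin{equation}\label{low}
\bm\omega+\sum_{j=1}^3\bm e_j\sin(x_{j+1}+s\omega_{j+1}).
\end{equation}
Integrating $\bm\phi(\cdot+s\bm\omega)$ over $[0,2\pi]$ against $\pi^{-1}\cos(\omega_{j+1}s)$ and $\pi^{-1}\sin(\omega_{j+1}s)$, we get exactly the fields \eqref{shear}. They belong to $\bm W$ because $\bm W$ is closed.

A stable subspace containing the plane \eqref{E2} contains $\bm\omega$, hence the fields \eqref{low}, and hence also \eqref{shear}. The remaining step therefore covers both assertions of the lemma.

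\medskip\noindent\textbf{Step 3.} Each field $\bm z$ in \eqref{shear} is a stationary solution of \eqref{burg}. For smooth $\bm w\in\bm W$, differentiation of $\MM_s^{\bm z}\bm w$ at $s=0$ gives
\begin{equation}\label{brack}
(\bm z\cdot\nabla)\bm w+(\bm w\cdot\nabla)\bm z\in\bm W.
\end{equation}
For $\bm l\in\Z^3$, let $W(\bm l)$ be the space of $\bm b\in\C^3$ such that $\bm be^{i\bm l\cdot\bm x}$ lies in the complexification of $\bm W$. By bilinearity, we may use \eqref{brack} with $\bm z=\bm e_je^{\pm ix_{j+1}}$ and $\bm w=\bm be^{i\bm l\cdot\bm x}$. This gives the rule
\begin{equation}\label{rule}
\bm b\in W(\bm l)\quad\Longrightarrow\quad l_j\bm b\pm b_{j+1}\bm e_j\in W(\bm l\pm\bm e_{j+1}).
\end{equation}

By \eqref{shear}, $\bm e_{j+1}\in W(\bm e_{j+2})$, so \eqref{rule} gives $\bm e_j\in W(\bm e_{j+1}+\bm e_{j+2})$ for every $j$. After a shift of the index, this reads $\bm e_{j+1}\in W(\bm e_{j+2}+\bm e_j)$. One more application of \eqref{rule} yields $\bm e_{j+1}+\bm e_j\in W(1,1,1)$. These three vectors are independent, so $W(1,1,1)=\C^3$.

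The linear map of $\bm b$ in \eqref{rule} has determinant $l_j^3$. Hence, when $l_j\ne0$, the property $W(\bm l)=\C^3$ is preserved by any change of the coordinate $l_{j+1}$. If $l_1\ne0$, we reach $\bm l$ along the path
\[
(1,1,1)\to(l_1,1,1)\to(l_1,1,l_3)\to(l_1,l_2,l_3).
\]
By cyclic symmetry, $W(\bm l)=\C^3$ for all $\bm l\ne0$. Finally, \eqref{rule} with $\bm l=-\bm e_{j+1}$ and $\bm b=\bm e_{j+1}$ gives $\bm e_j\in W(0)$. So $\bm W$ contains all trigonometric polynomials, and $\bm W=\bm H^k$.
\end{proof}

\subsection{Proof of Theorem \ref{Tmain}}\label{S32}

We deduce the theorem from approximate controllability with a parameter. Let $K$ be a compact metric space. For $\tau>0$, denote by $\UU_\tau$ the space of finite sums
\[
\bm\eta(\kappa,t)=\sum_ic_i(\kappa)\beta_i(t)\bm w_i,\qquad c_i\in C(K),\quad\beta_i\in C_c^\infty(0,\tau),\quad\bm w_i\in\bm E.
\]

\begin{theorem}\label{Tunif}
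Let $\bm E$ be generating, let $\e>0$, and let $\bm V_0,\bm V_1\in C(K,\HH^k)$ be such that $\bm V_0(\kappa)$ and $\bm V_1(\kappa)$ have the same mass for each $\kappa\in K$. Then there is $\bm\eta\in\UU_T$ such that, for each $\kappa$, the solution $\bm V(\kappa,\cdot)$ of \eqref{csys} with control $\bm\eta(\kappa,\cdot)$ and initial state $\bm V_0(\kappa)$ exists on $J_T$, and
\[
\sup_{\kappa\in K}\|\bm V(\kappa,T)-\bm V_1(\kappa)\|_k<\e.
\]
\end{theorem}

This is proved in Section \ref{S4}. When $K$ is a point, it gives the approximate controllability asserted in Theorem \ref{Tmain}.

Now let $\hat{\bm V}$ be a regular point of $\bm F$, with right inverse $\bm G:B\to\HH^k_\alpha$. Reduce the radius $r$ of $B$ so that $\|\bm G(\bm y)-\hat{\bm V}\|_k<\e/2$ on $B$. As $\bm G(B)$ is compact, there is $\e_0\in(0,\e/2)$ such that
\[
|\bm F(\bm V)-\bm y|\le r\quad\text{whenever }\bm y\in B,\ \bm V\in\HH^k_\alpha,\ \|\bm V-\bm G(\bm y)\|_k<\e_0.
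\]
Apply Theorem \ref{Tunif} with $K=B$, the constant initial state $\bm V_0$, the target $\bm V_1=\bm G$ and the accuracy $\e_0$. By Theorem \ref{Tpert}, $\bm V(\bm y,T)$ depends continuously on $\bm y$. Hence
\[
\bm y\mapsto\bm F(\hat{\bm V})+\bm y-\bm F(\bm V(\bm y,T))
\]
is a continuous map of $B$ into itself. Brouwer's theorem provides a fixed point $\bm y_*$. The control $\bm\eta(\bm y_*,\cdot)$ gives $\bm F(\bm V(\bm y_*,T))=\bm F(\hat{\bm V})$ and $\|\bm V(\bm y_*,T)-\hat{\bm V}\|_k<\e$. \qed

\section{Proof of Theorem \ref{Tunif}}\label{S4}

\subsection{Reduction to the control of the velocity}

Extend $\tilde{\bm f}$ to an element of $C(\R,\bm H^k)$. It is convenient to include the time in the state and to work in the space
\[
\XX=\R\times C(K,\HH^k).
\]
Let $X=(t,\bm V)\in\XX$ and $\bm\eta\in\UU_\tau$. For each $\kappa$, solve \eqref{csys} with the control $\bm\eta(\kappa,\cdot-t)$ and the value $\bm V(\kappa)$ at time $t$. If all these solutions exist up to time $t+\tau$, denote their final values by $\bm V'(\kappa)$ and put
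\[
S_\tau(X,\bm\eta)=(t+\tau,\bm V').
\]
We also set $S_0(X,0)=X$. Theorem \ref{Tpert}, used for families with $J=[0,1]$, $\bm Z=0$ and $\de=\tau$, has the following consequences.
\begin{enumerate}
\item[(a)] For fixed $\tau$ and $\bm\eta$, the map $S_\tau(\cdot,\bm\eta)$ is continuous from an open subset of $\XX$ to $\XX$.
\item[(b)] The map $(\tau,X)\mapsto S_\tau(X,0)$ is defined and continuous on an open subset of $[0,\infty)\times\XX$ containing $\{0\}\times\XX$.
\end{enumerate}

Write $X\go X'$ if $X'$ belongs to the closure in $\XX$ of the set of points $S_\tau(X,\bm\eta)$ with $\tau>0$ and $\bm\eta\in\UU_\tau$. By definition, this relation is preserved under limits in $X'$. It is also transitive. Indeed, let $X\go X'\go X''$, and choose a control taking $X'$ into a given open neighbourhood of $X''$. By (a), it does the same for all points near $X'$. One of these points is reached from $X$, and the two controls can be concatenated.

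The next lemma describes uncontrolled motion at a large velocity. All operations on families are performed pointwise in $\kappa$.

\begin{lemma}\label{Lfast}
Let $\bm Z\in C(K,\BB([s_0,s_1]))$, and let $(t_\de,\bm V_\de)\to(t,\bm V)$ in $\XX$ as $\de\to0^+$. Then, for small $\de>0$,
\[
\big(t_\de,\bm V_\de+\de^{-1}\bm Z(s_0)\big)\go\big(t_\de+\de(s_1-s_0),\bm V'_\de+\de^{-1}\bm Z(s_1)\big),
\]
where $\bm V'_\de\to\Lambda^{\bm Z}_{s_1,s_0}\bm V$ in $C(K,\HH^k)$.
\end{lemma}

\begin{proof}
Use the zero control and the substitution \eqref{ansatz}. We get problem \eqref{resc} with data $(\de,\bm Z,\bm V_\de,\bm q_\de)$, where $\bm q_\de(s)=\de\tilde{\bm f}(t_\de+\de(s-s_0))$. These data converge to $(0,\bm Z,\bm V,0)$ uniformly on $K$, so Theorem \ref{Tpert} applies.
\end{proof}

The following proposition says that the velocity can be changed arbitrarily in a negligible time, with a negligible effect on the density. We prove it in Subsection \ref{S42}.

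\begin{proposition}\label{Pvel}
If $\bm E$ is generating, then $(t,\bm V)\go(t,\bm V+\bm w)$ for all $(t,\bm V)\in\XX$ and $\bm w\in C(K,\bm H^k)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Tunif}]
\textbf{Step 1.} Let $\bm z:K\to C^\infty(\T^3,\R^3)$ be continuous, with $|D\bm z|\le1/2$ everywhere in the operator norm. The maps $\id+s\bm z$, $0\le s\le1$, are diffeomorphisms, and \eqref{char} defines $\bm Z\in C(K,\BB([0,1]))$. Proposition \ref{Pvel} and Lemma \ref{Lfast} give
\[
(t,\bm V)\go(t,\bm V+\de^{-1}\bm Z(0))\go(t+\de,\bm V'_\de+\de^{-1}\bm Z(1))\go(t+\de,\bm V'_\de).
\]
Letting $\de\to0$, we obtain $(t,\bm V)\go(t,\Lambda^{\bm Z}_{1,0}\bm V)$. By Lemma \ref{Llim}(i) and another use of Proposition \ref{Pvel}, the relation
\begin{equation}\label{push}
(t,\bm u,g)\go(t,\bm u',\chi_\sharp g)
\end{equation}
holds with $\chi=\id+\bm z$, for all continuous families $\bm u,\bm u',g$.

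More generally, let $\bm\xi:K\to C^\infty([0,1]\times\T^3,\R^3)$ be continuous, and let $\chi_s$ be its flow. For large $n$, each of the maps $\chi_{(i+1)/n}\circ\chi_{i/n}^{-1}$, $0\le i<n$, has the form $\id+\bm z$ considered above. By transitivity, \eqref{push} holds with $\chi=\chi_1$.

\medskip\noindent\textbf{Step 2.} We claim that
\begin{equation}\label{inst}
(t,\bm V_0)\go(t,\bm V_1)
\end{equation}
for every $t$ and all continuous families $\bm V_i=(\bm u_i,g_i)$, $i=0,1$, whose masses agree for each $\kappa$.

Put $g_i^n=\Pi_ng_i+\gamma_i^n$, where the numbers $\gamma_i^n(\kappa)$ are chosen so that $g_i^n$ has the same mass as $g_i$. Then $g_i^n:K\to C^\infty(\T^3)$ is continuous, and $g_i^n\to g_i$ in $C(K,H^k)$. For $s\in[0,1]$ define
\[
\rho^n(s)=(1-s)e^{g_0^n}+se^{g_1^n},\qquad\bm\xi^n(s)=\frac1{\rho^n(s)}\nabla\Delta^{-1}\big(e^{g_0^n}-e^{g_1^n}\big).
\]
The inverse Laplacian is applied here to a function of zero mean. We have $\p_s\rho^n+\nabla\cdot(\rho^n\bm\xi^n)=0$, so the time-one map $\chi^n$ of the flow of $\bm\xi^n$ satisfies $\chi^n_\sharp g_0^n=g_1^n$. Therefore
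\[
\chi^n_\sharp g_0-g_1^n=(g_0-g_0^n)\circ(\chi^n)^{-1}.
\]
The right-hand side is the value at $s=1$ of the solution of
\[
\p_s\gamma+\bm\xi^n\cdot\nabla\gamma=0,\qquad\gamma(0)=g_0-g_0^n.
\]
The functions $\rho^n$ are bounded in $H^k$ and bounded away from zero, uniformly in $n,s,\kappa$. Hence the fields $\bm\xi^n$ are uniformly bounded in $\bm H^k$. The energy estimate for the transport equation, based on \eqref{comm}, gives
\[
\|\chi^n_\sharp g_0-g_1^n\|_k\le C\|g_0-g_0^n\|_k
\]
with $C$ independent of $n$ and $\kappa$. Thus $\chi^n_\sharp g_0\to g_1$ in $C(K,H^k)$. By Step 1, $(t,\bm V_0)\go(t,\bm u_1,\chi^n_\sharp g_0)$, and \eqref{inst} follows as $n\to\infty$.

\medskip\noindent\textbf{Step 3.} It remains to arrive exactly at time $T$. By (b) and compactness, there is $\tau_0>0$ such that $S_\tau((t,\bm V_1),0)$ is defined for all $t\in J_T$ and $\tau\le\tau_0$. The uncontrolled motion conserves mass, so \eqref{inst} gives
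\[
(t,\bm V_1)\go S_\tau((t,\bm V_1),0)\go(t+\tau,\bm V_1).
\]
Starting from $(0,\bm V_0)\go(0,\bm V_1)$ and repeating this finitely many times, we get $(0,\bm V_0)\go(t,\bm V_1)$ for every $t\in J_T$.

Consider the set of points $X=(t,\bm V)$ with $t<T$ for which $S_{T-t}(X,0)$ is defined and lies at distance less than $\e$ from $(T,\bm V_1)$. By (b), this set is open and contains $(t,\bm V_1)$ for $t<T$ close to $T$. It therefore contains a point $S_\tau((0,\bm V_0),\bm\eta)$ with $\tau<T$ and $\bm\eta\in\UU_\tau$. The extension of $\bm\eta$ by zero to $J_T$ is the required control.
\end{proof}

\subsection{Proof of Proposition \ref{Pvel}}\label{S42}

Let $\bm W$ be the set of all $\bm w\in\bm H^k$ such that
\[
(t,\bm V)\go(t,\bm V+c\bm w)\quad\text{for all }(t,\bm V)\in\XX\text{ and }c\in C(K).
\]

\noindent\textbf{Step 1.} We show that $\bm W$ is a closed subspace containing $\bm E$. Let $\bm w\in\bm E$, and fix $\beta\in C_c^\infty(0,1)$ of integral one. The control $\bm\eta(\kappa,t')=\de^{-1}c(\kappa)\beta(t'/\de)\bm w$ belongs to $\UU_\de$. It leads to problem \eqref{resc} on $[0,1]$ with
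\[
\bm Z=0,\qquad\bm q(s)=\de\tilde{\bm f}(t+\de s)+c\beta(s)\bm w.
\]
For $\de=0$, the solution issued from $\bm V$ equals $\bm V+c\bm w$ at $s=1$. By Theorem \ref{Tpert}, $S_\de((t,\bm V),\bm\eta)$ is defined for small $\de$ and tends to $(t,\bm V+c\bm w)$. Hence $\bm E\subset\bm W$. Since the relation $\go$ is transitive and preserved under limits of the target, $\bm W$ is a closed linear subspace.

\medskip\noindent\textbf{Step 2.} We show that $\bm W$ is stable. Let $\bm Z\in\BB([0,\sigma])$ with $\bm Z(0),\bm Z(\sigma)\in\bm W$. Take $\bm w\in\bm W$, $c\in C(K)$ and $s\in[0,\sigma]$. We use the definition of $\bm W$ and Lemma \ref{Lfast} alternately, omitting any motion of zero duration. For small $\de$, this gives
\begin{align*}
(t,\bm V)&\go\big(t,\ \bm V+\de^{-1}\bm Z(0)\big)\\
&\go\big(t+\de s,\ \bm V'_\de+\de^{-1}\bm Z(s)\big)\\
&\go\big(t+\de s,\ \bm V'_\de+c\bm w+\de^{-1}\bm Z(s)\big)\\
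&\go\big(t+\de\sigma,\ \bm V''_\de+\de^{-1}\bm Z(\sigma)\big)\\
&\go\big(t+\de\sigma,\ \bm V''_\de\big),
\end{align*}
where $\bm V'_\de\to\Lambda^{\bm Z}_{s,0}\bm V$ and $\bm V''_\de\to\Lambda^{\bm Z}_{\sigma,s}(\Lambda^{\bm Z}_{s,0}\bm V+c\bm w)$ in $C(K,\HH^k)$. In the limit,
\begin{equation}\label{loop}
(t,\bm V)\go\big(t,\Lambda^{\bm Z}_{\sigma,s}(\Lambda^{\bm Z}_{s,0}\bm V+c\bm w)\big).
\end{equation}
The reversed solution $\check{\bm Z}$ also has both endpoints in $\bm W$. Relation \eqref{loop} for $\check{\bm Z}$ and $\bm w=0$, together with Lemma \ref{Llim}(iii), shows that $(t,\bm V')\go(t,\Lambda^{\bm Z}_{0,\sigma}\bm V')$ for every family $\bm V'$. Applying this to the right-hand side of \eqref{loop} and using Lemma \ref{Llim}(ii), we obtain
\[
(t,\bm V)\go\big(t,\Lambda^{\bm Z}_{0,s}(\Lambda^{\bm Z}_{s,0}\bm V+c\bm w)\big)=\big(t,\bm V+c\,\MM_s^{\bm Z(0)}\bm w\big).
\]
Thus $\MM_s^{\bm Z(0)}\bm w\in\bm W$.

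\medskip\noindent\textbf{Step 3.} Since $\bm E$ is generating, Steps 1 and 2 imply that $\bm W=\bm H^k$. Let $\bm w\in C(K,\bm H^k)$. The family $\Pi_n\bm w$ is a finite sum of terms $c_i(\kappa)\bm w_i$ with $c_i\in C(K)$ and $\bm w_i\in\bm W$. By transitivity, $(t,\bm V)\go(t,\bm V+\Pi_n\bm w)$. As $K$ is compact, $\Pi_n\bm w\to\bm w$ in $C(K,\bm H^k)$, and the proposition follows. \qed

\end{document}
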